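\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BS}{\mathit{BS}}
\newcommand{\HSS}{\widehat{\mathit{SS}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{Hadwiger's conjecture for topological bounds\\ in graphs and signed graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The box complex $\B(G)$ of a graph $G$ is built from its complete bipartite subgraphs, and $\tau(G)=\ind\B(G)+2$ is the largest lower bound on the chromatic number in the topological hierarchy of Matou\v{s}ek and Ziegler. We prove that every graph with $\tau(G)\ge t$ has a $K_t$ minor. Thus Hadwiger's conjecture holds with Lov\'asz's bound, or any other bound in this hierarchy, in place of the chromatic number. The previous guarantee was a $K_{\lfloor t/2\rfloor+1}$ minor.
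We show that a $K_t$ minor is already forced by one nonzero homology class of dimension $t-2$ in the neighbourhood complex, and that all its branch sets but one can be taken to have at most two vertices.
For signed graphs, we deduce the signed Hadwiger conjecture with the balanced chromatic number replaced by its topological lower bound.
\end{abstract}

\section{Introduction}

A \emph{$K_t$-model} in a graph $G$ is a family of $t$ disjoint nonempty vertex sets, called \emph{branch sets}, such that each induces a connected subgraph and every two are joined by an edge. The graph has a \emph{$K_t$ minor} if it has such a model. Unsigned graphs in this paper are finite and simple, and $N(v)$ is the set of neighbours of $v$.

\begin{definition}
A $K_t$-model is \emph{thin} if at most one of its branch sets has more than two vertices.
\end{definition}

Hadwiger~\cite{Had} conjectured that $\chi(G)\ge t$ forces a $K_t$ minor. This is true for $t\le6$~\cite{RST}. A counterexample for large $t$ was announced in September 2026~\cite{OpenAI}, and in it even the fractional chromatic number exceeds the order of the largest clique minor. It is therefore natural to ask which lower bounds on the chromatic number do force a clique minor of the same order. We consider the bounds that come from the Borsuk--Ulam theorem.

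\begin{definition}
The \emph{neighbourhood complex} $\N(G)$ consists of the vertex sets that have a common neighbour. The complex $\B_0(G)$ has two vertices $v^+,v^-$ for each $v\in V(G)$. Its faces are the sets $A^+\cup B^-$ such that every vertex of $A$ is adjacent to every vertex of $B$, where $A$ or $B$ may be empty. The \emph{box complex} $\B(G)$ consists of those faces for which both $A$ and $B$ belong to $\N(G)$.
\end{definition}

Exchanging $v^+$ and $v^-$ is a free $\Z_2$-action on $\B_0(G)$ and on $\B(G)$. The \emph{index} $\ind Y$ of a free $\Z_2$-complex $Y$ is the least $d$ for which there is an equivariant continuous map from $Y$ to the sphere $S^d$ with its antipodal action. Put
\[
\tau(G)=\ind\B(G)+2.
\]
Homomorphisms induce equivariant maps of box complexes, so $\tau(G)\le\tau(H)$ whenever $G$ has a homomorphism to $H$. We shall use the following known facts. Part (a) is in~\cite{MZ}, and part (b) is in~\cite{CLSW,Csorba}.

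\begin{proposition}\label{prop:known}
Let $G$ be a nonempty graph.
\begin{itemize}
\item[(a)] $\chi(G)\ge\tau(G)\ge\ind\B_0(G)+1$.
\item[(b)] $\B(G)$ is homotopy equivalent to $\N(G)$, and $\B_0(G)$ is homotopy equivalent to the suspension of $\N(G)$.
\end{itemize}
\end{proposition}

Lov\'asz~\cite{Lov} settled Kneser's conjecture by showing that $\chi(G)\ge k+3$ when $\N(G)$ is $k$-connected. Matou\v{s}ek and Ziegler~\cite{MZ} arranged this bound and those of B\'ar\'any, Sarkaria, Dol'nikov and K\v{r}\'i\v{z} in a hierarchy, with $\tau(G)$ at the top.

Csorba, Lange, Schurr and Wassmer~\cite{CLSW} proved that a graph with $\tau(G)\ge t$ contains $K_{\lfloor t/2\rfloor,\lceil t/2\rceil}$, and hence a $K_{\lfloor t/2\rfloor+1}$ minor; see also Simonyi and Tardos~\cite{ST}. Simonyi and Zsb\'an~\cite{SZ} studied the relaxations of several colouring conjectures, including Hadwiger's, in which $\chi$ is replaced by a topological bound. Steiner~\cite{Steiner} took up the question of whether such a bound could certify a counterexample to Hadwiger's conjecture. He showed that the $K_{\lfloor t/2\rfloor+1}$ minor can be chosen to be odd. He also obtained a full $K_t$ minor from the Dol'nikov--K\v{r}\'i\v{z} bound, which lies at the bottom of the hierarchy. To our knowledge the factor $1/2$ had not been improved even for Lov\'asz's original bound.

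Our main result removes this factor for the whole hierarchy.

\begin{theorem}\label{thm:main}
For every positive integer $t$, every graph $G$ with $\tau(G)\ge t$ has a $K_t$ minor. Moreover, $G$ has a thin $K_t$-model.
\end{theorem}

In particular, Hadwiger's conjecture holds for every graph whose chromatic number is attained by one of these bounds. The order of the minor is best possible, since $\tau(K_t)=t$. Long odd cycles show that one large branch set may be needed, and triangle-free Kneser graphs show that branch sets with two vertices cannot be avoided.

We derive Theorem~\ref{thm:main} from a statement in which the group action plays no part.

\begin{theorem}\label{thm:homology}
Let $t\ge2$ and let $M$ be an abelian group. If $\widetilde H_{t-2}(\N(G);M)\ne0$, then $G$ has a thin $K_t$-model.
\end{theorem}

This applies to bipartite graphs as well. For example, if a finite simplicial complex has nonzero reduced homology in dimension $d\ge0$, then the incidence graph of its vertices and facets has a $K_{d+2}$ minor. A different homological criterion for minors, concerning nerves of families of connected subgraphs, was proved up to $K_5$ by Holmsen, Kim and Lee~\cite{HKL}.

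We now turn to signed graphs. In a \emph{signed graph} $(G,\sigma)$ each edge $e$ has a sign $\sigma(e)\in\{+1,-1\}$. We allow parallel edges of opposite signs, exclude negative loops, and regard every vertex as carrying a positive loop. \emph{Switching} by a function $s:V(G)\to\{+1,-1\}$ multiplies the sign of each edge $uv$ by $s(u)s(v)$, and we write $\sigma'\equiv\sigma$ for a signature obtained in this way. A vertex set is \emph{balanced} if some switching makes all edges inside it positive. The \emph{balanced chromatic number} $\chi_b(G,\sigma)$ is the least number of balanced sets covering $V(G)$. A \emph{minor} of $(G,\sigma)$ is obtained by switching, deleting vertices or edges, and contracting positive edges.

Let $(G,\pm)$ be the signed graph in which every edge of $G$ is present with both signs. Jim\'enez, McDonald, Naserasr, Nurse and Quiroz~\cite{JMNNQ} conjectured that $\chi_b(G,\sigma)\ge t$ forces a $(K_t,\pm)$ minor, and proved that this is equivalent to Hadwiger's conjecture.

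Write $(G,\sigma)^-$ for the spanning graph of negative edges. By a result of Zaslavsky~\cite{Zas}, $\chi_b(G,\sigma)$ is the minimum of $\chi((G,\sigma')^-)$ over all $\sigma'\equiv\sigma$. The following parameter is therefore a lower bound on $\chi_b$.

\begin{definition}
For a finite nonempty signed graph $(G,\sigma)$, let
\[
\tau_b(G,\sigma)=\min_{\sigma'\equiv\sigma}\tau\bigl((G,\sigma')^-\bigr).
\]
\end{definition}

\begin{theorem}\label{thm:signed}
Every finite signed graph with $\tau_b(G,\sigma)\ge t$ has a $(K_t,\pm)$ minor.
\end{theorem}

Note that $\tau_b(G,\pm)=\tau(G)$. Kuffner, Naserasr, Wang, Yu, Zhou and Zhu~\cite{KNWYZZ} determined the balanced chromatic numbers of the Kneser and Schrijver signed graphs by a topological argument, which they also expressed through Borsuk signed graphs. In Section~\ref{sec:signed} we show that $\tau_b$ is at least the bound given by their method.

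The proof of Theorem~\ref{thm:homology} has two stages. A homology class of $\B_0(G)$ is supported on $A^+\cup B^-$ for two vertex sets $A$ and $B$. As long as these sets meet, we take a common vertex as a branch set and pass to its link, which lowers the dimension by one. Once they are disjoint, each remaining dimension supplies a vertex on each side, and we match these vertices to form the other branch sets.

\section{Clique minors from the neighbourhood complex}

Fix a graph $G$. A \emph{pair} is an ordered pair $(A,B)$ of subsets of $V(G)$, which may intersect. It \emph{contains} $(A',B')$ if $A'\subseteq A$ and $B'\subseteq B$. Its \emph{links} are the pairs
\[
\bigl(A\setminus\{a\},\,B\cap N(a)\bigr)\quad(a\in A),
\qquad
\bigl(A\cap N(b),\,B\setminus\{b\}\bigr)\quad(b\in B).
\]

\begin{definition}
The only \emph{$0$-pair} is $(\varnothing,\varnothing)$. For $t\ge1$, a \emph{$t$-pair} is a pair $(A,B)$ of nonempty sets such that
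\begin{itemize}
\item[(i)] no vertex of $A$ is adjacent to all of $B$, and no vertex of $B$ is adjacent to all of $A$;
\item[(ii)] every link of $(A,B)$ contains a $(t-1)$-pair.
\end{itemize}
\end{definition}

The definition is symmetric in the two sides.

\begin{lemma}\label{lem:size}
Let $(A,B)$ be a $t$-pair with $t\ge1$. Then every vertex of $A$ has at least $t-1$ neighbours in $B$, and $|B|\ge t$. If $|B|=t$, then for every $b\in B$ there is an $a\in A$ with $N(a)\cap B=B\setminus\{b\}$.
\end{lemma}
\begin{proof}
By (ii) and induction, $|B\cap N(a)|\ge t-1$ for every $a\in A$. By (i), $B$ has a further vertex. If $|B|=t$ and $b\in B$, take $a\in A$ not adjacent to $b$. It must be adjacent to the other $t-1$ vertices of $B$.
\end{proof}

Let $X(A,B)$ be the subcomplex of $\B_0(G)$ induced by $A^+\cup B^-$. The link of $a^+$ in this complex is $X(A\setminus\{a\},B\cap N(a))$, and similarly for $b^-$. The next lemma uses the standard deletion and link argument for independence complexes; compare~\cite{DHS}.

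\begin{lemma}\label{lem:pair}
If $t\ge0$ and $\widetilde H_{t-1}(X(A,B);M)\ne0$, then $(A,B)$ contains a $t$-pair.
\end{lemma}
\begin{proof}
We use induction on $t$, the case $t=0$ being trivial. Let $t\ge1$. We may assume that $(A,B)$ is minimal subject to the hypothesis. The complex $X=X(A,B)$ has a vertex and is not a cone. This gives (i), and it also shows that both sides are nonempty. For each vertex $x$ of $X$ there is an exact sequence
\[
\widetilde H_{t-1}(X-x;M)\longrightarrow\widetilde H_{t-1}(X;M)\longrightarrow\widetilde H_{t-2}(\lk x;M).
\]
The first group is zero by minimality, so the last is nonzero. Now (ii) follows by induction.
\end{proof}

\subsection{Pairs with disjoint sides}

In this subsection $A\cap B=\varnothing$. We work in the bipartite graph $J$ with sides $A$ and $B$ formed by the edges of $G$ between them, and all neighbourhoods are taken in $J$.

\begin{lemma}\label{lem:cycle}
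If $(A,B)$ is a $3$-pair, then $J$ has a cycle of length at least six.
\end{lemma}
\begin{proof}
The link of $a\in A$ contains a $2$-pair $(A',B')$. Any vertex of $A'$ has both a neighbour and a non-neighbour in $B'\subseteq N(a)$. Hence $a$ has two neighbours with different neighbourhoods. The same holds for every vertex of $B$.

Keep one vertex from each class of vertices with equal neighbourhoods. The kept vertices induce a graph $J'$ of minimum degree at least two, in which distinct vertices still have distinct neighbourhoods. Suppose $J'$ has no cycle of length at least six, and let $v_0v_1v_2v_3\cdots$ be a longest path in $J'$. All neighbours of $v_0$ in $J'$ lie on the path, so they are exactly $v_1$ and $v_3$. The path $v_2v_1v_0v_3\cdots$ is also longest, so $v_2$ has the same neighbours, a contradiction.
\end{proof}

Call a model in $J$ \emph{rooted} if each of its branch sets meets $B$. A vertex of $B$ that lies in no branch set is \emph{spare}. The spare vertex in the next statement is what allows the induction to continue.

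\begin{proposition}\label{prop:rooted}
Let $(A,B)$ be a $t$-pair with disjoint sides, where $t\ne2$. Then $J$ has a thin rooted $K_t$-model. If $t\ge4$ and $|B|>t$, the model can be chosen to have a spare vertex.
\end{proposition}
\begin{proof}
The cases $t=0$ and $t=1$ are trivial. For $t=3$, divide the cycle of Lemma~\ref{lem:cycle} into two consecutive paths with two vertices each and the remaining path.

Let $t\ge4$, and suppose first that $B=\{b_1,\ldots,b_t\}$. By Lemma~\ref{lem:size} there are vertices $a_i$ with $N(a_i)=B\setminus\{b_i\}$. Take the branch sets $\{a_{i+1},b_i\}$, with indices modulo $t$. The $i$th and $j$th sets are adjacent unless $j\equiv i+1$ and $i\equiv j+1$, which is impossible. So assume from now on that $|B|>t$.

\medskip\noindent\emph{The case $t=4$.}
Fix $b\in B$. By Lemma~\ref{lem:cycle}, applied to a $3$-pair in the link of $b$, there is a cycle $a_1b_1a_2b_2\cdots a_kb_k$ with $k\ge3$ that avoids $b$ and has all $a_i\in N(b)$. Put $T_i=\{a_i,b_i\}$. Then
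\[
\{b\},\quad T_1,\quad T_2,\quad T_3\cup\cdots\cup T_k
\]
is a thin rooted $K_4$-model. If it has no spare vertex, then $B=\{b,b_1,\ldots,b_k\}$ and $k\ge4$. Choose $a\in A$ not adjacent to $b$. This vertex is not on the cycle, and it has at least three neighbours among the $b_i$. As $k\ge4$, two of them have indices that are not cyclically consecutive. After rotating the indices, they are $b_1$ and $b_j$ with $3\le j\le k-1$. Now
\[
\{b\},\quad T_1,\quad T_2,\quad T_3\cup\cdots\cup T_j\cup\{a\}
\]
is a thin rooted $K_4$-model in which $b_k$ is spare.

\medskip\noindent\emph{The case $t\ge5$, with some $a\in A$ of degree at least $t$.}
Let $(A',B')$ be a $(t-1)$-pair in the link of $a$. By induction it carries a thin rooted $K_{t-1}$-model, and we can arrange that this model misses a vertex $b\in N(a)$. Indeed, if $B'\ne N(a)$ this is automatic, and otherwise $|B'|>t-1$ and induction provides a spare vertex. Every branch set meets $B'\subseteq N(a)$, so we may add the branch set $\{a,b\}$. By (i) there is a vertex of $B$ outside $N(a)$, and it is spare.

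\medskip\noindent\emph{The case $t\ge5$, with every vertex of $A$ of degree $r=t-1$.}
By Lemma~\ref{lem:size} this is the only remaining case. A $(t-1)$-pair in the link of $a\in A$ now has second side $N(a)$. The last part of that lemma gives the following exchange property.
\begin{itemize}
\item[$(*)$] For every $a\in A$ and $x\in N(a)$ there are $a'\in A$ and $y\in B\setminus N(a)$ with $N(a')=(N(a)\setminus\{x\})\cup\{y\}$.
\end{itemize}
Let $R$ be a set of $r-2$ neighbours of some vertex of $A$. Form a graph on $B\setminus R$ by joining $x$ and $y$ when $R\cup\{x,y\}$ is the neighbourhood of a vertex of $A$. This graph has an edge, and by $(*)$ it has no vertex of degree one. So it has a cycle $Z$. Let $c_2,b_1,b_2,c_1$ be consecutive vertices of $Z$, where $c_1=c_2$ if $Z$ is a triangle. Write
\[
S=R\cup\{b_1,b_2\}=\{b_1,\ldots,b_r\}.
\]
Using $Z$ for $i\le2$ and $(*)$ for $i\ge3$, we find distinct $a_0,\ldots,a_r\in A$ and vertices $c_i\in B\setminus S$, not necessarily distinct, with
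\[
N(a_0)=S,\qquad N(a_i)=(S\setminus\{b_i\})\cup\{c_i\}\quad(1\le i\le r).
\]

Let $J^*$ be obtained from $J$ by deleting $S\cup\{a_0,\ldots,a_r\}$. The edges of $Z-b_1-b_2$ correspond to distinct vertices of $A$ with exactly $r-2$ neighbours in $S$, and these vertices lie in $J^*$. Thus $J^*$ has a path from $c_1$ to $c_2$, possibly of length zero. Among all paths in $J^*$ from some $c_i$ to some $c_j$ with $i\ne j$, let $P$ be a shortest one. We no longer need $Z$, so we may permute the indices $1,\ldots,r$ and assume that $P$ joins $c_1$ to $c_2$. Consider the $t$ disjoint connected sets
\[
\{a_0,b_r\},\qquad \{a_{i+1},b_i\}\quad(1\le i\le r-1),\qquad \{a_1\}\cup V(P).
\]
The first is adjacent to the middle ones through the edges $a_0b_i$, and to the last through $b_ra_1$. For $i<j$, the $i$th and $j$th middle sets are joined by $b_ia_{j+1}$. The last set is joined to the first middle set by $c_2a_2$, and to the others by $a_1b_i$. So these sets form a thin rooted $K_t$-model.

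If $P$ has length zero, the model uses only $t$ vertices of $B$ and therefore has a spare vertex. Otherwise the minimality of $P$ shows that $c_3\notin V(P)$, and $c_3$ is spare.
\end{proof}

The exception $t=2$ is necessary: two disjoint edges form a $2$-pair with no rooted $K_2$-model.

\subsection{Proof of Theorem~\ref{thm:homology}}

We deal with this exception by choosing the first vertex carefully. The argument for the next lemma is the one used for Dirac's theorem on simplicial vertices of chordal graphs~\cite{Dirac}.

\begin{lemma}\label{lem:start}
Every nonempty graph $H$ has a vertex $u$ with the following property. For every clique $C$ containing $u$, all common neighbours of $C$ lie in one component of $H-C$.
\end{lemma}
\begin{proof}
Call $(C,b,b')$ a \emph{split} if $C$ is a clique and $b,b'$ are common neighbours of $C$ in different components of $H-C$. If there is no split, any vertex will do. Otherwise choose a split for which the component $D$ of $H-C$ containing $b$ is as small as possible. We claim that $u=b$ has the required property.

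Suppose $(C',x,x')$ is a split with $b\in C'$. The clique $C$ meets at most one component of $H-C'$. So we may assume that the component $D'$ of $H-C'$ containing $x$ is disjoint from $C$. Since $D'$ is connected and $x$ is adjacent to $b$, we have $D'\subseteq D$. But $b\notin D'$, contrary to the choice of $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
By Proposition~\ref{prop:known}(b), $\widetilde H_{t-1}(\B_0(G);M)\ne0$. Lemma~\ref{lem:pair} gives a $t$-pair $(A_0,B_0)$. Let $H$ be the subgraph of $G$ induced by $A_0\cup B_0$, and let $u_1$ be a vertex of $H$ as in Lemma~\ref{lem:start}. By symmetry we may assume that $u_1\in A_0$.

Given $u_j\in A_{j-1}$, use (ii) to choose a $(t-j)$-pair $(A_j,B_j)$ with
\[
A_j\subseteq A_{j-1}\setminus\{u_j\},\qquad B_j\subseteq B_{j-1}\cap N(u_j).
\]
If $A_j\cap B_j\ne\varnothing$, choose $u_{j+1}$ in this intersection and continue. The process stops at some $s\le t$ with $A_s\cap B_s=\varnothing$.

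Every vertex of $B_j$ is adjacent to $u_1,\ldots,u_j$. As $u_{j+1}\in B_j$ for $1\le j<s$, the set $C=\{u_1,\ldots,u_s\}$ is a clique. It is disjoint from $A_s\cup B_s$, and each vertex of $B_s$ is a common neighbour of $C$. It now suffices to find a thin $K_{t-s}$-model in $H-C$ all of whose branch sets meet $B_s$, since the vertices of $C$ can then be added as $s$ further branch sets.

If $t-s\ne2$, Proposition~\ref{prop:rooted} gives such a model. If $t-s=2$, take distinct $b,b'\in B_s$. By the choice of $u_1$ there is a path $P$ from $b$ to $b'$ in $H-C$, and we use the branch sets $\{b\}$ and $V(P)\setminus\{b\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We use equivariant obstruction theory in the following form~\cite[Section~II.3]{tD}. Let $Y$ be a finite simplicial complex with a simplicial involution that fixes no point. For a $\Z[\Z_2]$-module $M$, let $H^i_{\Z_2}(Y;M)$ be the cohomology of the equivariant cochains of $Y$ with values in $M$. If $d\ge1$ and $H^i_{\Z_2}(Y;\pi_{i-1}(S^d))=0$ for every $i>d$, then there is an equivariant map $Y\to S^d$. The following consequence is standard, and we give the short argument.

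\begin{lemma}\label{lem:index}
Let $Y$ be as above and let $d\ge1$. If $H_i(Y;M)=0$ for all $i>d$ and all abelian groups $M$, then $\ind Y\le d$.
\end{lemma}
\begin{proof}
By the universal coefficient theorems, the finitely generated group $H_d(Y;\Z)$ is torsion-free, and $H^i(Y;M)=0$ for all $i>d$ and all $M$.

Let $M$ be a $\Z[\Z_2]$-module, and let $M'$ be the kernel of the surjection $\Z[\Z_2]\otimes_{\Z}M\to M$ given by $g\otimes m\mapsto gm$. Equivariant cochains with values in the induced module $\Z[\Z_2]\otimes_{\Z}M$ are the same as ordinary cochains with values in $M$. The chain groups of $Y$ are free $\Z[\Z_2]$-modules, so we have an exact sequence
\[
H^i(Y;M)\longrightarrow H^i_{\Z_2}(Y;M)\longrightarrow H^{i+1}_{\Z_2}(Y;M').
\]
All groups vanish above the dimension of $Y$. Descending induction on $i$ gives $H^i_{\Z_2}(Y;M)=0$ for every $i>d$ and every module $M$.
\end{proof}

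\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $t=1,2,3$, the inequality $\chi(G)\ge\tau(G)\ge t$ gives a vertex, an edge or a cycle, respectively, and hence a thin $K_t$-model. Let $t\ge4$ and suppose that $G$ has no thin $K_t$-model. Then it has no thin model of any larger clique. By Theorem~\ref{thm:homology} and Proposition~\ref{prop:known}(b), $H_i(\B(G);M)=0$ for all $i\ge t-2$ and all $M$. Lemma~\ref{lem:index} gives $\ind\B(G)\le t-3$, so $\tau(G)\le t-1$.
\end{proof}

\section{Minors of signed graphs}\label{sec:signed}

To pass to signed graphs we contract balanced sets, following the reduction of the signed conjecture to Hadwiger's conjecture in~\cite{JMNNQ}.

\begin{proof}[Proof of Theorem~\ref{thm:signed}]
Partition $V(G)$ into as few sets as possible, each of them balanced and inducing a connected subgraph. Let $\sigma'\equiv\sigma$ be positive on all edges inside the parts. If two parts were joined by edges of one sign only, their union would be connected and balanced. So any two adjacent parts are joined by edges of both signs. Let $H$ be the adjacency graph of the parts. Contracting a spanning tree of each part shows that $(H,\pm)$ is a minor of $(G,\sigma)$.

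Every negative edge of $(G,\sigma')$ joins two different parts. Hence $(G,\sigma')^-$ has a homomorphism to $H$, and $\tau(H)\ge\tau_b(G,\sigma)\ge t$. By Theorem~\ref{thm:main}, $H$ has a $K_t$-model. In $(H,\pm)$, contract a positive spanning tree of each branch set and delete the superfluous vertices and edges. The result is $(K_t,\pm)$.
\end{proof}

We now compare $\tau_b$ with the method of~\cite{KNWYZZ}. A \emph{homomorphism} of signed graphs is a vertex map which, after some switching of the source, takes every edge to an edge of the same sign.

\begin{definition}[\cite{KNWYZZ}]
Let $d\ge0$ and $0<\eps<2$. The \emph{Borsuk signed graph} $\BS(d,\eps)$ has vertex set $S^d$. For $\eta\in\{+1,-1\}$, it has an edge $xy$ of sign $\eta$ whenever $\|x-\eta y\|\le\eps$.
\end{definition}

\begin{proposition}\label{prop:borsuk}
If $\BS(d,\eps)$ has a homomorphism to a finite signed graph $(G,\sigma)$, then $\tau_b(G,\sigma)\ge d+1$.
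\end{proposition}
\begin{proof}
The hypothesis is preserved when $(G,\sigma)$ is switched, so it suffices to show that $\tau((G,\sigma)^-)\ge d+1$. Let $\varphi$ be the homomorphism and let $s$ be the accompanying switching of $\BS(d,\eps)$. For $v\in V(G)$ put
\[
Z_v=\{s(y)y:\varphi(y)=v\},\qquad p_v(x)=\max\{0,\ \eps/2-\dist(x,Z_v)\},
\]
where distances are Euclidean and $p_v=0$ if $Z_v$ is empty. Given $x\in S^d$, assign weight $p_v(x)$ to $v^+$ and weight $p_v(-x)$ to $v^-$. The total weight is positive, since $x$ or $-x$ lies in $Z_{\varphi(x)}$.

Suppose $u^+$ and $v^-$ both have positive weight. Then there are $y,z$ with $\varphi(y)=u$, $\varphi(z)=v$ and $\|s(y)y+s(z)z\|<\eps$. Thus $yz$ is an edge of sign $-s(y)s(z)$. After switching by $s$ it is negative, so $uv$ is a negative edge of $(G,\sigma)$. The normalized weights therefore define an equivariant map $S^d\to\B_0((G,\sigma)^-)$. The Borsuk--Ulam theorem and Proposition~\ref{prop:known}(a) complete the proof.
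\end{proof}

For a set $\{i_1<\cdots<i_k\}\subseteq\{1,\ldots,n\}$, consider the alternating set $\{i_1,-i_2,i_3,\ldots,(-1)^{k-1}i_k\}$. These sets are the vertices of the Schrijver signed graph $\HSS(n,k)$. Two of them, $S$ and $T$, are joined by a positive edge if $S\cap(-T)=\varnothing$ and by a negative edge if $S\cap T=\varnothing$. It is shown in~\cite{KNWYZZ} that $\chi_b(\HSS(n,k))=n-k+1$. The map constructed in Section~3 of that paper, followed by the switching which makes each first entry positive, is a homomorphism $\BS(n-k,\eps)\to\HSS(n,k)$ for $n>k$ and small $\eps$. Proposition~\ref{prop:borsuk} and Theorems~\ref{thm:main} and~\ref{thm:signed} now give the following.

\begin{corollary}
Let $n>k\ge1$. Then $\tau_b(\HSS(n,k))=n-k+1$. Every finite signed graph to which $\HSS(n,k)$ has a homomorphism has a $(K_{n-k+1},\pm)$ minor, and the negative edges of each of its switchings contain a thin $K_{n-k+1}$-model.
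\end{corollary}

In~\cite{KNWYZZ} it is shown that every switching of $\HSS(n,2)$ contains a negative $K_{n-1}$, and that some switching of $\HSS(7,4)$ contains no negative $4$-chromatic Schrijver graph. The corollary shows that the first statement extends to all $k$ when subgraphs are replaced by minors.

\medskip
\noindent\textbf{Concluding remarks.} The Colin de Verdi\`ere parameter $\mu$ is minor-monotone and satisfies $\mu(K_t)=t-1$~\cite{CdV}. So Theorem~\ref{thm:main} also gives $\tau(G)\le\mu(G)+1$. A counterexample to the corresponding conjecture for $\chi$ is announced in~\cite{OpenAICdV}.

Steiner's bound $\lfloor t/2\rfloor+1$ reaches further than Theorem~\ref{thm:main} in two respects. It holds for combinatorial refinements of $\tau$, such as the zigzag number, which our proof does not cover. It also gives an odd minor, that is, an all-negative clique as a minor of the all-negative signed graph on $G$. Theorem~\ref{thm:homology} cannot be strengthened in this way, because it applies to bipartite graphs. Any proof for odd minors would have to make essential use of the involution on the box complex. Does every graph with $\tau(G)\ge t$ have an odd $K_t$ minor?

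\end{document}
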